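\documentclass[12pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\CM}{\mathcal M}
\newcommand{\CA}{\mathcal A}
\newcommand{\TT}{\mathsf T}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{A mass gap for $\Phi^4_3$ throughout the ordered phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that whenever the $\Phi^4_3$ model is spontaneously magnetised, its plus and minus phases have a mass gap and are exponentially mixing in space. No low temperature assumption is made. As a corollary, the spectral gap of the dynamical $\Phi^4_3$ model on a torus of side $L$ is at most $e^{-cL^2}$ at every temperature below the critical one.
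\end{abstract}

\tableofcontents

\section{Introduction}

Recall that the dynamical $\Phi^4_3$ model \cite{Hai14} is the singular stochastic PDE
\begin{equation}\label{e:SPDE}
\partial_t\Phi=\Delta\Phi-\lambda\Phi^3-(m-\infty)\Phi+\sqrt2\,\xi\;,
\end{equation}
where $\xi$ is space-time white noise in three space dimensions, $\lambda>0$, and the mass $m\in\R$ plays the role of a temperature. On a torus, the strong Feller property \cite{HM18b} and the support theorem \cite{HS22} show that \eqref{e:SPDE} has exactly one invariant measure, whatever the value of $m$. These results therefore do not see the phase transition of the model, and one would like to know what the invariant measures look like when the volume is large.

The answer is well understood at high temperature. For large $m$ the infinite volume measure has a mass gap \cite{FO76,BFS83} and the dynamic on $\R^3$ is exponentially ergodic \cite{DHYZ25}. A log-Sobolev inequality holds as long as the susceptibility is bounded \cite{BD24}, see also \cite{BDW25} for its dynamical consequences in two dimensions. Much less is known once the symmetry $\Phi\mapsto-\Phi$ is broken. That this happens was shown in \cite{FSS76}. For sufficiently negative $m$, surface order large deviations and the resulting decay of the spectral gap were obtained in \cite{CGW22}. In two dimensions, a mass gap is known at very low temperature from the expansion of \cite{GJS76}. To our knowledge, in three dimensions a mass gap was not known at any point of the two-phase region.

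In this article we prove that there is a mass gap in the whole of that region, up to the critical point. We also extend the bound of \cite{CGW22} on the spectral gap of \eqref{e:SPDE} to the same range. The precise statements are Theorems~\ref{theo:gap} and~\ref{theo:dyn} below.

For the Ising model on $\Z^d$, the corresponding exponential decay is the main result of \cite{DGR20}, which builds on \cite{Pis96,Bod05}. The ordered phase of the lattice $\phi^4$ model was studied in \cite{GPPS22,GPPS25}. These works use percolation representations and modify configurations at the lattice scale, at a cost which degenerates in the continuum limit.

Our proof uses no such representation and has three steps. We first show that, in the ordered phase, a perturbation cannot change the magnetisation in some region without changing the energy there by a comparable amount. Lowering the mass in a layer is then almost as effective as applying a magnetic field to it. Moving such a layer across the torus shows that the magnetisation hardly changes when a period is doubled. With the Lee--Yang theorem, this implies that on one large torus the transfer matrix is dominated by two eigenvalues. Finally, the error in this last statement is squared whenever the size of the torus is doubled, and this yields the gap. Only two ultraviolet estimates are needed: a moment bound on the unit torus, and a bound at large mass from \cite{BD24}.

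\begin{remark}
We make no claim about $m\ge m_c$, about the size of the gap as $m\uparrow m_c$, or about the speed at which \eqref{e:SPDE} relaxes within one phase. We also do not address rotation invariance.
\end{remark}

Several of our tools have a history. The comparison of ratios of correlation functions in Section~\ref{sec:contact} is a continuum substitute for an inequality of Lebowitz \cite{Leb77}. Lemma~\ref{lem:cover} uses the change of variables of \cite{EM75}, and Lemma~\ref{lem:Simon} uses the conditioning that underlies \cite{BD24}. Continuing a decay estimate in the magnetic field by means of the Lee--Yang theorem goes back to \cite{PL74}. Reading one partition function in several directions is Nelson's symmetry \cite{GRS72}. We recall doubling arguments for traces, similar to that of Section~\ref{sec:doubling}, from finite size criteria for quantum spin chains, and we claim no priority for that idea.

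The article is organised as follows. Section~\ref{sec:setup} introduces the model, the results and the inequalities that we use. The three steps above occupy Sections~\ref{sec:energy}, \ref{sec:period} and~\ref{sec:gap}. We return to the dynamic in Section~\ref{sec:dyn}. The proofs of two a priori estimates are collected in an appendix.

\section{Setup}\label{sec:setup}

Fix $\lambda>0$ and let $\eps\in 2^{-\mathbf N}$ be small. A \emph{torus} is a set $\prod_{i=1}^3(\eps\Z/a_i\Z)$ with $a_i\in\{1,2,4,\ldots\}$, and $V=a_1a_2a_3$ is its volume. Except in Section~\ref{sec:doubling}, the $a_i$ differ by at most a factor two. We write $\int$ for $\eps^3\sum$. We set $X(f)=\int Xf$ for a function $f$, $X(B)=\int_BX$ for a set $B$, and $\bar\phi=V^{-1}\int\phi$.

Given a mass function $\mu$ and a field $h\ge0$, a \emph{system} is the probability measure
\begin{equation}\label{e:system}
\frac1Z\exp\Big(-\int\Big[\frac12\phi(-\Delta_\eps)\phi+\frac\lambda4\phi^4+\frac{\mu+c_\eps}2\phi^2-h\phi\Big]\Big)\,d\phi\;.
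\end{equation}
Here $\Delta_\eps$ is the nearest neighbour Laplacian and $c_\eps=-3\lambda C_1(0)+6\lambda^2\int C_1^3$, with $C_1$ the kernel of $(1-\Delta_\eps)^{-1}$ on $(\eps\Z)^3$. We also allow some of the terms $\eps\phi_x\phi_y$ in the exponent, called bonds, to be multiplied by factors in $[0,1]$. A bond with factor $0$ is \emph{cut}. A system is \emph{homogeneous} if $\mu$ and $h$ are constant and no bond is weakened. We write
\begin{gather*}
M(x)=\av{\phi_x}\;,\qquad G(x,y)=\av{\phi_x\phi_y}\;,\qquad E(x)=G(x,x)\;,\\
g(x,y)=G(x,y)-M(x)M(y)\;,
\end{gather*}
and $G_S(x)=G(0,x)$ for the homogeneous system with mass $S$ and zero field.

Consider the cubic torus of side $L$, with mass $m$ and zero field. As $\eps\to0$, the measures \eqref{e:system} have bounded moments and converge to the invariant measure $\nu_L$ of \eqref{e:SPDE}, and their stationary Langevin dynamics converge to the stationary solution. This combines tightness \cite{GH21}, convergence of the dynamics \cite{HM18a}, global existence \cite{MW17} and uniqueness \cite{HM18b,HS22}. (The various conventions for $c_\eps$ amount to shifts of $m$.) The magnetisation in a constant field $h$ then converges as well. By Lemmas~\ref{lem:cover} and~\ref{lem:apriori} below, its limit increases with $L$ to a finite value $M_\infty(m,h)$. Set
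\[
M^*(m)=\lim_{h\downarrow0}M_\infty(m,h)\;,\qquad m_c=\sup\{m:M^*(m)>0\}\;.
\]
The function $M^*$ is non-increasing, and $m_c>-\infty$ by \cite{FSS76,CGW22}. Let $\nu^+$ be any limit point of the tight sequence $\nu_L(\,\cdot\,|\,\bar\phi>0)$, and let $\nu^-$ be its image under $\phi\mapsto-\phi$.

\begin{theorem}\label{theo:gap}
For every $m<m_c$ there exists $\gamma_*>0$ such that the following holds. The measure $\nu^+$ is translation invariant and reflection positive, and has magnetisation $M^*(m)$. If $F$ and $F'$ are bounded measurable functions of the field in $\{x_i<0\}$ and $\{x_i>t\}$ respectively, with $t>0$, then
\begin{equation}\label{e:mixing}
|\Cov_{\nu^+}(F,F')|\le e^{-\gamma_*t}\,\|F\|_\infty\|F'\|_\infty\;.
\end{equation}
In particular, the Osterwalder--Schrader Hamiltonian of $\nu^+$ has a unique vacuum and no spectrum in $(0,\gamma_*)$.
\end{theorem}

\begin{theorem}\label{theo:dyn}
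Let $m<m_c$. The measures $\nu^\pm$ are invariant for \eqref{e:SPDE} on $\R^3$. Furthermore, there exists $c>0$ such that the spectral gap of \eqref{e:SPDE} in $L^2(\nu_L)$ is at most $e^{-cL^2}$ for all large dyadic $L$.
\end{theorem}

From now on $m<m_c$ is fixed and $M^*=M^*(m)>0$. Constants may depend on $\lambda$ and $m$, but never on $\eps$ or on the torus. ``For large $L$'' means for $L\ge L_0$ and $\eps\le\eps_0(L)$, and $o(1)$ refers to the same order of limits. We denote by $\Lambda$ the torus with sides $(L,2L,2L)$ and by $\tilde\Lambda$ the cubic torus of side $2L$. Quantities on $\tilde\Lambda$ carry a tilde.

\subsection{Correlation inequalities}

We use the FKG inequality and the following facts, see \cite{SG73,FFS92}.
\begin{itemize}
\item[(C1)] \emph{Griffiths.} Correlation functions are non-negative. They increase with the field and the bonds, and decrease with the mass.
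\item[(C2)] \emph{GHS.} The function $g$ decreases with the field, so $M$ is concave in the field, and
\begin{equation}\label{e:GHS}
0\le\Cov(\phi_x,\phi_y\phi_z)\le M(y)g(x,z)+M(z)g(x,y)\;.
\end{equation}
\item[(C3)] \emph{Gaussian bound} \cite{New75}. Even correlation functions are bounded by their Wick expansion in $G$. This includes the case $h\ge0$, by adding a ghost spin. In particular, $\mathrm{Var}\int f\phi^2\le2\iint f(x)f(y)G(x,y)^2$ for $f\ge0$, and $-\partial_SG_S\le G_S*G_S$.
\item[(C4)] \emph{Lee--Yang.} For a homogeneous system, $h\mapsto M$ extends analytically to $\{\mathrm{Re}\,h>0\}$, with non-negative real part.
\item[(C5)] \emph{Gaussian domination} \cite{FSS76}. For a homogeneous system and $\int f=0$, one has $\av{e^{\phi(f)}}\le\exp(\frac12\int f(-\Delta_\eps)^{-1}f)$. Hence the average of $\phi$ over a cube or a square of side $r$ differs from $\bar\phi$ by a sub-Gaussian variable with variance parameter $C/r$.
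\item[(C6)] \emph{Ding--Song--Sun} \cite{DSS23}, \cite[Sec.~2]{BD24}. For a field of arbitrary sign, $g$ lies pointwise between $0$ and the two-point function at zero field.
\item[(C7)] \emph{Reflection} \cite{MMS77}. The function $G_S(x)$ is non-increasing in each $|x_i|\in[0,a_i/2]$.
\end{itemize}

Consider two independent systems $\phi_1,\phi_2$ with the same mass and with fields $h_1\ge|h_2|$. We write $[X]=X_1-X_2$ for the difference of any quantity between the two. Set $s=(\phi_1+\phi_2)/\sqrt2$ and $d=(\phi_1-\phi_2)/\sqrt2$, and let $\CM$ be the $\sigma$-algebra generated by $|s|$ and $|d|$. One has $2(\phi_1^4+\phi_2^4)=s^4+d^4+6s^2d^2$. Given $\CM$, the signs of $s$ and of $d$ are therefore two independent Ising ferromagnets with non-negative fields. It follows that $\E[X|\CM]\ge0$ for every power series $X$ in $s$ and $d$ with non-negative $\CM$-measurable coefficients. For such $X$, any $\CM$-measurable $\Psi$ and any $T>0$,
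\begin{equation}\label{e:trunc}
|\av{X\Psi}|\le T\av X+\|X\|_2\,\|\Psi\mathbf 1_{|\Psi|>T}\|_2\;.
\end{equation}

\begin{lemma}\label{lem:Simon}
Given a system and $W\ge0$, let $G^W$ be the two-point function with mass $\mu+W$ and zero field. Then, as integral kernels,
\[
g\le G^W+G^WWg\;,\qquad M\le G^W(h+WM)\;.
\]
\end{lemma}

\begin{proof}
Let $Y=W\phi+\sqrt W\zeta$ with $\zeta$ an independent white noise on the torus. Given $Y$, the law of $\phi$ has mass $\mu+W$ and field $h+Y$. By (C6), its covariance is at most $G^W$, so $(G^WY)(y)-\E[\phi_y|Y]$ is increasing in $Y$. The pair $(\phi,Y)$ is ferromagnetic, so the FKG inequality gives
\[
\Cov(\phi_x,\E[\phi_y|Y])\le\Cov(\phi_x,(G^WY)(y))=(G^WWg)(y,x)\;.
\]
Adding the mean conditional covariance proves the first bound. For the second, apply the first to $h$ in the system with field $th$ and integrate over $t\in[0,1]$.
\end{proof}

\begin{lemma}\label{lem:cover}
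Consider a homogeneous system, and let a tilde refer to the torus with one period doubled. Let $y^*$ be the translate of $y$ by the original period. Then, for $x,y$ in a fundamental slab,
\[
M\le\tilde M\;,\qquad|G(x,y)-\tilde G(x,y)|\le\tilde G(x,y^*)-M^2\;.
\]
\end{lemma}

\begin{proof}
Let $(s,d)$ be as above for two copies of the original system. On the double cover, let $\tilde s_x,\tilde d_x=(\phi_x\pm\phi_{x^*})/\sqrt2$. The two actions agree, except that the bonds of $\tilde d$ across one plane have the opposite sign. Set
\[
u_1,u_2=(\tilde s\pm s)/\sqrt2\;,\qquad u_3,u_4=(d\pm\tilde d)/\sqrt2\;.
\]
Given the $|u_i|$, the terms of the total exponent that depend on signs are the ordinary bonds, bonds $u_3(x)u_4(y)$ across the plane, the field $2hu_1$, and $\frac32\lambda u_1u_2u_3u_4$. All have non-negative coefficients, so all correlations of the $u_i$ are non-negative. This gives $\av{\tilde s}\ge\av s$, $\av{\tilde s_x\tilde s_y}\ge\av{s_xs_y}$ and $\av{d_xd_y}\ge\av{\tilde d_x\tilde d_y}$, which are the claimed bounds.
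\end{proof}

\subsection{A priori bounds and two operations on systems}

The proofs of Lemmas~\ref{lem:apriori} and~\ref{lem:cut} are given in the appendix.

\begin{lemma}\label{lem:apriori}
There exist $K\ge m+1$ and a dyadic number $a\le1/2$ such that the following hold.
\begin{enumerate}
\item For $K\le S\le4\eps^{-2}$ and $r\ge0$, one has $\int_{|x_i|\ge r}G_S\le CS^{-1}e^{-c\sqrt S\,r}$.
\item For $|x_i|\ge1$, one has $G_K(x)+\int_K^\infty G_S(x)\,dS\le Ce^{-c|x_i|}$.
\item On $\Lambda$ and $\tilde\Lambda$ with $L$ large, $G_K(x)\ge c$ for $|x|_\infty\le2a$.
\item Every system with $\mu\ge m$ and $h\le H$ satisfies $M\le C(1+H)$, and $\|G(x,\cdot)\|_{L^{5/2}(B)}\le C_H$ for all unit cubes $B$.
\end{enumerate}
\end{lemma}

The constants $K$ and $a$ are fixed from now on. An increase of the mass can be compensated by a field.

\begin{lemma}\label{lem:comp}
There exists $H$ such that, if $\mu\ge m$, $h\le2$ and $0\le W\le K-m$, then replacing $(\mu,h)$ by $(\mu+W,h+HW)$ does not decrease $M$.
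\end{lemma}

\begin{proof}
Follow the path $(\mu+tW,h+\kappa(t)W)$ with $\kappa(0)=0$ and $\dot\kappa=C(3+(K-m)\kappa)$, where $C$ is the constant of Lemma~\ref{lem:apriori}(4). Then $\dot\kappa\ge\sup M$, and \eqref{e:GHS} gives $\partial_tM(x)\ge\int W(y)(\dot\kappa-M(y))g(x,y)\,dy\ge0$. Take $H=\kappa(1)$.
\end{proof}

A thick massive layer can be cut at almost no cost.

\begin{lemma}\label{lem:cut}
Consider a system with $\mu\ge m$ and $h\le H'$, whose mass is at least $K$ on a slab of thickness $\ell\ge1$. Cutting all bonds across the central plane of the slab lowers $M(x)$ by at most $C_{H'}Ve^{-c\ell}$, for every $x$ outside the slab.
\end{lemma}

\section{The energy controls the magnetisation}\label{sec:energy}

In this section we compare two systems on $\Lambda$ or $\tilde\Lambda$ that differ only in their fields. For a set $Q$, we write $Q_w$ for its $w$-neighbourhood.

\subsection{From the energy to the two-point function}\label{sec:contact}

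\begin{proposition}\label{prop:contact}
Let the two systems have the same mass $\mu$, with values in $[m,m+1]$, and fields $0\le h_2\le h_1\le h_0\le1$. Assume that $M_1\ge M^*/2$. Let $Q$ be a dyadic cube of side $r\ge1$ and let $\rho=r^{-3}\mathbf 1_Q$. Then, for $w\ge1$, $T\ge w^{13}$ and $\theta\in(0,\frac12]$,
\[
[\av{\phi(\rho)^2}]\le CrT\Big(Te^{Cw^6/\theta}\,[E](Q_w)^{1-\theta}+e^{-c\sqrt T}+(h_0+e^{-cw})\,[M](Q)\Big)\;.
\]
\end{proposition}

\begin{proof}
By (C1), $[M]$, $[G]$ and $[E]$ are non-negative. Divide $Q$ into cells of side $a$, and let $B\subset Q$ be a cube of side $2a$ made of cells. The overlap
\[
O(\psi)=\int\psi\,\phi_1\phi_2=\frac12\int\psi\,(s^2-d^2)
\]
is $\CM$-measurable. If $|\psi|\le C\mathbf 1_B$, then (C3), the Cauchy--Schwarz inequality and Lemma~\ref{lem:apriori}(4) give $\av{O(\psi)^{2n}}\le((2n-1)!!)^2C^n$. Thus $O(\psi)$ has exponential tails.

\emph{Step 1: a local change of the mass.} Let $f=(K-\mu)\mathbf 1_{B_w}$ and $F=\exp(-\frac12\int f\phi^2)$. Write $E^t$ for the energy when the mass is $\mu+tf$, and use a prime for quantities at $t=1$. By (C3), the second derivative of $t\mapsto\log\av{F^t}_i$ is at most $Cw^6$ for all $t\ge0$. Consequently $\hat F_i=F(\phi_i)^t/\av{F^t}_i$ satisfies $\|\hat F_i\|_p\le e^{Cpw^6}$ for $t\le1$ and $p\ge1$.

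The product $\hat F_1\hat F_2$ is $\CM$-measurable. Let $X=\int f(\phi_1^2-\phi_2^2)=2\int fsd$. Then $\|X\|_2\le Cw^3$, by (C3) and because $[E]\le M_1^2$ by (C2). Since $\E[X|\CM]\ge0$, H\"older's inequality yields
\[
[E^t](f)=\av{X\hat F_1\hat F_2}\le\av X^{1-\theta}\|X\|_2^\theta\|\hat F_1\hat F_2\|_{2/\theta}\le Ce^{Cw^6/\theta}[E](Q_w)^{1-\theta}=:\xi_*\;.
\]
Integrating over $t$, we find $0\le\log(\av F_2/\av F_1)\le\xi_*$. Hence $\xi=1-\av F_1/\av F_2$ lies in $[0,\xi_*]$.

Next, note that
\[
F(\phi_2)-F(\phi_1)=2\exp\Big(-\frac14\int f(s^2+d^2)\Big)\sinh\Big(\frac12\int fsd\Big)\;.
\]
We can thus apply \eqref{e:trunc} to $(F(\phi_2)-F(\phi_1))/\av F_2$, which has mean $\xi$ and $L^2$ norm at most $2e^{Cw^6}$. Take $\Psi=O(\mathbf 1_B)$ and $\Psi=O(\mathbf 1_B)^2$. The left hand sides of \eqref{e:trunc} are then the absolute values of
\[
\int_B\big(M_1M_2'-(1-\xi)M_1'M_2\big)\;,\qquad\iint_{B\times B}\big(G_1G_2'-(1-\xi)G_1'G_2\big)\;.
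\]
Set $\mathsf e=T\xi_*+e^{-c\sqrt T}$. Since $T\ge w^{13}$, we obtain after rearranging that
\begin{equation}\label{e:ratios}
\int_BM_1[M']\le\int_BM_1'[M]+C\mathsf e\;,\qquad\iint_{B\times B}G_2'[G]\le\iint_{B\times B}G_2[G']+C\mathsf e\;.
\end{equation}

\emph{Step 2: screening.} The primed systems have mass $K$ on $B_w$ and at most $K$ elsewhere. By Lemma~\ref{lem:apriori}(3), $G_2'\ge G_K\ge c$ on $B\times B$. Lemma~\ref{lem:Simon} with $W=K-\mu-f$ and Lemma~\ref{lem:apriori}(1) give $M_1'\le C(h_0+e^{-cw})$ on $B$. By (C2),
\[
[G'](y,z)\le M_1'(y)[M'](z)+[M'](y)M_1'(z)\;.
\]
The first bound in \eqref{e:ratios} gives $[M'](B)\le C[M](B)+C\mathsf e$, because $M_1\ge M^*/2$. The second then gives
\begin{equation}\label{e:D}
[G](B\times B)\le C\mathsf e+C(h_0+e^{-cw})[M](Q)=:D\;.
\end{equation}

\emph{Step 3: longer distances.} Fix a cell $b_0$. For a cell $b$, write $G_i(b,y)=\int_bG_i(z,y)\,dz$ and
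\[
R(b)=\int_{b_0}\Big(1-\frac{G_2(b,y)}{G_1(b,y)}\Big)\,dy\;.
\]
Since $G_1(z,y)\ge M_1(z)M_1(y)$, one has $c\le G_1(b,y)\le C$. So $R(b)$ is comparable to $[G](b\times b_0)$, and $R(b_0)\le CD$. For adjacent cells $b,b'$, let $\psi(y)=\mathbf 1_{b_0}(y)/(G_1(b,y)G_1(b',y))$. Then
\[
R(b')-R(b)=\big\langle\big(s(b)d(b')-d(b)s(b')\big)\,O(\psi)\big\rangle\;.
\]
We apply \eqref{e:trunc} to each of the two products. Their expectations add up to $[G](b\times b')\le D$, so $|R(b')-R(b)|\le TD+Ce^{-cT}$. Summing along a path of at most $Cr$ cells and averaging over $b$ and $b_0$ completes the proof.
\end{proof}

\subsection{Long range order on the torus}

As a first application, we identify the law of $\bar\phi$ at zero field.

\begin{proposition}\label{prop:LRO}
On $\Lambda$ and on $\tilde\Lambda$, with mass $m$ and zero field, $|\bar\phi|\to M^*$ in probability, and each exponential moment of $\bar\phi$ stays bounded. Furthermore, there exists $\delta\in(0,1)$ such that, for large $L$, the system on $\Lambda$ with mass $m+\delta$ and field $h\ge(\log L)/V$ has $M\ge0.9M^*$.
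\end{proposition}

\begin{proof}
By Lemma~\ref{lem:cover}, the magnetisation on both tori tends to $M_\infty$. For any mass at least $m$ and fixed $u>0$, one has $\av{e^{u\bar\phi}}\le e^{uM(m,u/V)}\le e^{u(M^*+o(1))}$. This bounds the exponential moments and shows that $(|\bar\phi|-M^*)_+\to0$ in $L^2$. It therefore suffices to prove that
\begin{equation}\label{e:LRO}
\liminf_{\delta\downarrow0}\,\liminf_{L\to\infty}\,\liminf_{\eps\to0}\,\av{\bar\phi^2}_{m+\delta}\ge(M^*)^2\;.
\end{equation}
Indeed, the first claim then follows from (C1). The second follows from Jensen's inequality, which gives $uM(u/V)\ge\log\av{\cosh u\bar\phi}\ge u\av{|\bar\phi|}-\log2$.

By (C4), the functions $\kappa\mapsto M_\infty(m+2\delta,\kappa\delta)$ are analytic with non-negative real part on the right half-plane. For real $\kappa>2H$ and small $\delta$, they lie between $M^*$ and $M_\infty(m,\kappa\delta)$, by Lemma~\ref{lem:comp} and (C1). Vitali's theorem then implies that
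\begin{equation}\label{e:Vitali}
\lim_{\delta\downarrow0}M_\infty(m+2\delta,\kappa\delta)=M^*\qquad\text{for every }\kappa>0\;.
\end{equation}
Let $h=\kappa\delta$. Computing a mixed derivative of $\log Z$ in two ways, we have
\[
\int_{m+\delta}^{m+2\delta}\big(E(m',h)-E(m',0)\big)\,dm'=2\int_0^h\big(M(m+\delta,h')-M(m+2\delta,h')\big)\,dh'\le C\kappa\delta\;.
\]
There is thus $m'\in[m+\delta,m+2\delta]$ at which the fields $h_1=h$ and $h_2=0$ give $[E]\le C\kappa$. We apply Proposition~\ref{prop:contact} to this pair, with $\theta=\frac12$ and $T=w^{13}$. Its assumption on $M_1$ holds by \eqref{e:Vitali} when $\delta$ is small and $L$ is large.

Given $r$, the resulting bound is at most $1/r$ if we choose first $w$ large, then $\kappa$ small, and then $\delta$ small. Using (C1) and (C5), we get
\[
\av{\bar\phi^2}_{m+\delta}\ge\av{\phi(\rho)^2}_2-C/r\ge M(m+2\delta,\kappa\delta)^2-C/r\;.
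\]
Since $r$ is arbitrary, \eqref{e:LRO} follows from \eqref{e:Vitali}.
\end{proof}

\subsection{An almost linear bound}

We fix $\delta$ as in Proposition~\ref{prop:LRO}. In this subsection $w=(\log\log L)^2$, and $r$ is the dyadic number in $[\log^2L,2\log^2L)$.

\begin{proposition}\label{prop:linear}
There exists $A\ge1$ such that the following holds for large $L$. Consider two systems on $\Lambda$ with the same mass, taking values in $[m,m+\delta]$. Let $h_2=h$ be a constant in $[4A(\log L)/V,L^{-1/2}]$, and let $h\le h_1\le2L^{-1/2}$. Then every dyadic cube $Q$ of side $r$ satisfies
\[
[M](Q)\le L^{o(1)}[E](Q_w)+L^{-40}\;.
\]
\end{proposition}

\begin{proof}
Let $t=A\log L$. We first show that $\av{e^{-t\phi(\rho)}}_i\le e^{-tM^*/2}$. By the FKG inequality, it is enough to consider $i=2$.

The fields $h_\pm=h\pm t\rho$ satisfy $h_+\ge|h_-|$. The energy is therefore pointwise larger for $h_+$ than for $h_-$, the difference being $2\av{sd}$. Hence $Z(h_-)/Z(h_+)$ increases with the mass. Together with (C1), this gives
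\[
\av{e^{-t\phi(\rho)}}_2\le\av{e^{t\phi(\rho)}}_m\,\frac{\av{e^{-t\phi(\rho)}}_{m+\delta}}{\av{e^{t\phi(\rho)}}_{m+\delta}}\;,
\]
where the systems on the right are homogeneous with field $h$. By (C5) and Cauchy--Schwarz, $\av{e^{\pm t\phi(\rho)}}\le\av{e^{\pm2t\bar\phi}}^{1/2}e^{Ct^2/r}$, and $t^2/r\le A^2$. Now
\[
\av{e^{2t\bar\phi}}_m\le e^{2tM(m,h+2t/V)}\le e^{2.2tM^*}\;,\qquad\av{e^{-2t\bar\phi}}_{m+\delta}\le e^{-2tM(m+\delta,h/2)}\le e^{-1.8tM^*}\;.
\]
The denominator is at least $e^{0.9tM^*}$ by Jensen's inequality. This proves the claim.

Let $\mathsf S=\E[s(\rho)|\CM]\ge0$ and $\mathsf D=\E[d(\rho)|\CM]\ge0$. By the conditional Jensen inequality,
\[
\PP(\mathsf S<M^*/4)\le e^{\sqrt2tM^*/4}\av{e^{-\sqrt2ts(\rho)}}\le e^{-tM^*/2}\;.
\]
Since the signs of $s$ and $d$ are conditionally independent and $\|\mathsf D\|_2\le C$,
\[
[\av{\phi(\rho)^2}]=2\av{\mathsf{SD}}\ge cr^{-3}[M](Q)-CL^{-AM^*/4}\;.
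\]
We compare this with Proposition~\ref{prop:contact}, taking $T=\log^3L$ and $\theta=(\log L)^{-1/2}$. The term containing $[M](Q)$ is absorbed into the left hand side, since $r^4T(2L^{-1/2}+e^{-cw})\to0$. Moreover, $e^{Cw^6/\theta}=L^{o(1)}$ and $x^{1-\theta}\le L^{100\theta}x+L^{-50}$ for all $x\ge0$. It remains to choose $A$ with $AM^*/4\ge41$.
\end{proof}

\section{Doubling a period}\label{sec:period}

We now compare the homogeneous systems on $\Lambda$ and $\tilde\Lambda$. Throughout this section $V$ is the volume of $\Lambda$, and $\mathbf e_1$ is the first basis vector.

\subsection{Moving a layer across the torus}

\begin{proposition}\label{prop:front}
For large $L$, one has $0\le\tilde M-M\le L^{-10}$ in each of the following cases.
\begin{enumerate}
\item The mass is $m$ and $4A(\log L)/V\le h\le L^{-1/2}$.
\item The mass $m'$ belongs to $[m,K]$ and $L^{-1/2}\le h\le1$.
\end{enumerate}
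In the second case, one also has $\tilde g(0,L\mathbf e_1)\le L^{-10}$.
\end{proposition}

\begin{proof}
The lower bound is Lemma~\ref{lem:cover}. Let $\ell=L^{1/10}$ and $\varsigma(x)=1/(1+e^{-x})$. For $k\in[L/8,L/4]$, set
\[
\varsigma_k(x)=\varsigma\big((|x_1|-k)/\ell\big)\;,\qquad\varsigma_k'(x)=\varsigma'\big((|x_1|-k)/\ell\big)\;.
\]
We have $\varsigma_k\le C\varsigma_k'$ on $\{|x_1|\le k+\ell\}$, and $\varsigma_k'\ge c$ on the layer $\mathcal L=\{k\le|x_1|\le k+\ell\}$. We define a \emph{$k$-system} on $\Lambda$ and a quantity $\CA$ as follows.

In the first case, the $k$-system has mass $m+\delta\varsigma_k$ and field $h$. We take $\CA=\eta^{-1}\log\av{e^{\eta\phi(B_0)}}$, where $\eta=L^{-11}$ and $B_0$ is a unit cube at the origin. This is the average over $t\in[0,\eta]$ of $M(B_0)$ with the additional field $t\mathbf 1_{B_0}$. Comparison results for $M$ therefore apply to $\CA$, and $|\CA-M|\le C\eta$ for homogeneous systems.

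In the second case, the $k$-system has mass $m'$ and field $h(1-\varsigma_k)$, and $\CA=M(0)$.

We write $\CA$, $\tilde\CA$ and $\CA_k$ for the values in the two homogeneous systems and in the $k$-system. Let $R_k(y)\ge0$ be the derivative of $\CA_k$ with respect to the field at $y$. By (C1), $\CA_k\le\CA$.

\emph{Step 1.} We claim that
\begin{equation}\label{e:upper}
\tilde\CA\le\CA_k+C\int\varsigma_k'R_k+CVe^{-c\ell}\;.
\end{equation}
Start from the homogeneous system on $\tilde\Lambda$. Raise its mass to $K$ on $\mathcal L$ and to the mass of the $k$-system on $\{|x_1|<k\}$. Call the increase $W$, and add the field $HW$. By Lemma~\ref{lem:comp}, this does not decrease $\CA$.

Now cut both components of $\mathcal L$, at the cost given by Lemma~\ref{lem:cut}. This isolates a slab containing the origin, which we can regard as a subset of $\Lambda$. On this slab, the mass is at least that of the $k$-system, and the field exceeds that of the $k$-system by at most $C\varsigma_k'$. By (C1), the value of $\CA$ for the slab is at most its value for the $k$-system with the additional field $C\varsigma_k'$. Concavity in the field then gives \eqref{e:upper}.

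\emph{Step 2.} In the second case, $\partial_k\CA_k=\frac h\ell\int\varsigma_k'R_k$.

In the first case, compare the $k$-system with and without the additional field $\eta\mathbf 1_{B_0}$. Then $R_k=[M]/\eta$ and
\[
\partial_k\CA_k=\frac\delta{2\ell\eta}\int\varsigma_k'\,[E]\;.
\]
The weight $\varsigma_k'$ varies by a bounded factor on each of the sets $Q_w$ of Proposition~\ref{prop:linear}. Summing that proposition over a partition into cubes, we obtain
\[
\partial_k\CA_k\ge L^{-1/5}\int\varsigma_k'R_k-L^{-25}\;.
\]

\emph{Step 3.} In the first case, \eqref{e:upper} now shows that
\[
\partial_k(\tilde\CA-\CA_k)\le-cL^{-1/5}(\tilde\CA-\CA_k)+2L^{-25}\;.
\]
Integrating over $k\in[L/8,L/4]$ gives $\tilde\CA-\CA\le\tilde\CA-\CA_{L/4}\le L^{-24}$, whence $\tilde M-M\le L^{-10}$. In the second case, the rate is at least $cL^{-3/5}$ and the error term is $CVe^{-c\ell}$. Thus $\tilde\CA-\CA_{L/4}\le e^{-c\ell}$.

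It remains to bound $\tilde g$ in the second case. The same proof applies if the $k$-systems are defined on $\tilde\Lambda$. By concavity in the field,
\[
h\int\varsigma_{L/4}(y)\,\tilde g(0,y)\,dy\le\tilde\CA-\CA_{L/4}\le e^{-c\ell}\;.
\]
So the $L^1$ norm of $\tilde g(0,\cdot)$ on $\{|y_1|\ge L/4\}$ is at most $e^{-c\ell}$, with a smaller $c$. The same holds for $G_K$. It also holds for their $L^2$ norms on this set, by interpolation with Lemma~\ref{lem:apriori}(4). Finally, $\tilde g\le G_K+(K-m')G_K*\tilde g$ by Lemma~\ref{lem:Simon}. At the point $L\mathbf e_1$, one of the two arguments in the convolution always lies in that set. The claim follows from Cauchy--Schwarz and Lemma~\ref{lem:apriori}(2).
\end{proof}

\subsection{The partition function at zero field}

For homogeneous systems, set $I=2\log Z-\log\tilde Z$. Then
\begin{equation}\label{e:dI}
\partial_hI=-2V(\tilde M-M)\le0\;,\qquad|\partial_mI|=V|\tilde E-E|\le V\big(\tilde g(0,L\mathbf e_1)+\tilde M^2-M^2\big)\;,
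\end{equation}
by Lemma~\ref{lem:cover}.

\begin{proposition}\label{prop:seed}
One has $I(m,0)\le\log2+o(1)$.
\end{proposition}

\begin{proof}
At fixed $\eps$ the sites decouple as $S\to\infty$, so $I(S,0)\to0$. By \eqref{e:dI} and Lemma~\ref{lem:apriori}(2), it follows that $I(K,1)\le I(K,0)\le CVe^{-cL}$.

Let $u_0=4A\log L$. We move along straight segments from $(K,1)$ to $(m,1)$, and then to $(m,u_0/V)$. By \eqref{e:dI} and Proposition~\ref{prop:front}, we obtain $I(m,u_0/V)\le CVL^{-10}$.

To reach smaller fields, write $h=u/V$ and consider
\[
F(u)=\frac12\Big(\frac{\tilde M-1}{\tilde M+1}-\frac{M-1}{M+1}\Big)=\frac{\tilde M-M}{(1+M)(1+\tilde M)}\;.
\]
By (C4), $F$ is analytic and bounded by $1$ on the right half-plane. It is at most $L^{-10}$ on $[u_0,2u_0]$. Seen from $u\in(0,u_0)$, the harmonic measure of this segment in the slit half-plane is at least $cu/u_0$, by scale invariance and Hopf's lemma. The two constants theorem then gives $\tilde M-M\le Ce^{-cu}$ for $0<u\le u_0$. Therefore
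\[
I(m,u/V)\le Ce^{-cu}+o(1)\;.
\]
On the other hand, for fixed $u$, Proposition~\ref{prop:LRO} shows that
\[
I(m,0)-I(m,u/V)=\log\frac{\av{e^{2u\bar\phi}}_{\tilde\Lambda}}{\av{e^{u\bar\phi}}_\Lambda^2}=\log\frac{\cosh(2uM^*)}{\cosh^2(uM^*)}+o(1)\le\log2+o(1)\;.
\]
We conclude by letting $u\to\infty$.
\end{proof}

\section{The mass gap}\label{sec:gap}

From now on all systems are homogeneous, with mass $m$ and zero field.

\subsection{Propagation to all scales}\label{sec:doubling}

Let $Z(a,b,c)$ be the partition function of the torus with these sides. (In this subsection, $a,b,c$ denote side lengths.) One has $Z(a,b,c)=\Tr\TT^a$, where $\TT^\eps$ is the transfer matrix for the cross-section $(b,c)$. It is a positive semidefinite trace class operator with a positive kernel, and it commutes with the spin flip $U$. We set
\[
\Pi(a;b,c)=\frac{Z(2a,b,c)}{Z(a,b,c)^2}\in(0,1]\;,\qquad q=-\log(2\Pi)\;,\qquad\alpha(a;b,c)=\frac{\Tr(U\TT^a)}{\Tr\TT^a}\;.
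\]
These are symmetric in $b$ and $c$. The numerator of $\alpha$ is the partition function with antiperiodic boundary conditions in the first direction, so $\alpha>0$. Define
\[
\zeta_L=\max\{q(L;2L,2L),\,\alpha(L;2L,2L),\,\alpha(2L;L,2L)\}\;.
\]

\begin{lemma}\label{lem:start}
One has $\zeta_L=o(1)$.
\end{lemma}

\begin{proof}
The bound on $q=I(m,0)-\log2$ is Proposition~\ref{prop:seed}. To bound $\alpha$, consider $\Lambda$ in any direction, with period $a$. Let $\sigma$ be the sign of the average of $\phi$ over a cross-section. By (C5) and Proposition~\ref{prop:LRO}, $\av{\sigma_0\sigma_{a/2}}=1-o(1)$. Since $\sigma$ anticommutes with $U$,
\[
2\Tr(U\TT^a)=\Tr U(\TT^a-\sigma\TT^a\sigma)\le2\|\TT^{a/2}\|_{\rm HS}\,\|\TT^{a/2}-\sigma\TT^{a/2}\sigma\|_{\rm HS}\;.
\]
The square of the last norm is $2Z(1-\av{\sigma_0\sigma_{a/2}})$. Hence $\alpha^2\le2(1-\av{\sigma_0\sigma_{a/2}})$.
\end{proof}

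\begin{proposition}\label{prop:double}
There are universal constants $C$ and $\zeta_0>0$ such that $\zeta_L\le\zeta_0$ implies $\zeta_{2L}\le C\zeta_L^2$. Consequently, there exist $L_0,\eps_0,\gamma_*>0$ such that $\zeta_L\le e^{-2\gamma_*L}$ for all dyadic $L\ge L_0$ and all $\eps\le\eps_0$.
\end{proposition}

\begin{proof}
Let $p_j$ be the eigenvalues of $\TT^a/\Tr\TT^a$. Let $p_e$ and $p_o$ be the largest ones in the even and odd sectors of $U$, and let $\iota=1-p_e-p_o$. The two sectors have total weights $(1\pm\alpha)/2$, so
\begin{equation}\label{e:iota}
2\Pi=2\sum_jp_j^2\le(1+\alpha)p_e+(1-\alpha)p_o\le1+\alpha^2-(1-\alpha)\iota\;.
\end{equation}
In particular $q\ge-\alpha^2$. Write $\zeta=\zeta_L$. We use three rules.

\emph{Rule 1.} If $q,\alpha\le C\zeta$ at $(a;b,c)$, then $q\le C\zeta^2$ and $\alpha\le C\zeta$ at $(2a;b,c)$. Indeed, \eqref{e:iota} gives $\iota\le C\zeta$, and so $|p_e-p_o|\le C\zeta$. The new eigenvalues are $p_j^2/\Pi$. The new values thus satisfy $\iota'\le\iota^2/\Pi$, $2\Pi'\ge(1-\iota')^2$ and $\alpha'\le(|p_e-p_o|+\iota^2)/\Pi$.

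\emph{Rule 2.} Computing $Z(2a,2b,c)/Z(a,b,c)^4$ in two ways gives
\[
q(a;2b,c)+2q(b;a,c)=2q(a;b,c)+q(b;2a,c)\;.
\]

\emph{Rule 3.} One has $\alpha(a;2b,c)\le\alpha(a;b,c)^2/\Pi(b;a,c)$. Indeed, the antiperiodic system has a positive semidefinite transfer matrix in the second direction, so its partition function is at most squared when $b$ is doubled.

We measure lengths in units of $L$, so that $q(1;2,2)$, $\alpha(1;2,2)$ and $\alpha(2;1,2)$ are at most $\zeta$. Applying Rule~1 twice,
\[
q(2;2,2)\le C\zeta^2\;,\qquad\alpha(2;2,2)\le C\zeta\;,\qquad\alpha(4;2,2)\le C\zeta\;.
\]
By Rule~2, $q(1;4,2)+2q(2;1,2)\le C\zeta$. Since $q(2;1,2)\ge-\zeta^2$ and $q(1;4,2)\ge-\log2$, it follows that $q(1;4,2)\le C\zeta$ and that $\Pi(2;1,2)$ is bounded below. Rule~3 gives $\alpha(1;4,2),\alpha(2;4,1)\le C\zeta^2$. Rule~1 then gives
\[
q(2;4,2)\le C\zeta^2\;,\qquad\alpha(2;4,2)\le C\zeta\;.
\]
By Rule~2 again, $q(1;4,4)+2q(2;1,4)\le C\zeta$. As before, $q(1;4,4)\le C\zeta$ and $\Pi(2;1,4)$ is bounded below. Thus $\alpha(1;4,4)\le C\zeta^2$ by Rule~3, and $q(2;4,4)\le C\zeta^2$ by Rule~1. Finally, Rule~3 yields
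\[
\alpha(2;4,4)\le\frac{\alpha(2;2,4)^2}{\Pi(2;2,4)}\le C\zeta^2\;,\qquad\alpha(4;4,2)\le\frac{\alpha(4;2,2)^2}{\Pi(2;4,2)}\le C\zeta^2\;.
\]
This shows that $\zeta_{2L}\le C\zeta_L^2$. By Lemma~\ref{lem:start}, we can choose $L_0$ and $\eps_0$ such that $\zeta_{L_0}\le\min(\zeta_0,1/(2C))$ for all $\eps\le\eps_0$. Then $C\zeta_L\le2^{-L/L_0}$ by induction.
\end{proof}

The proof also shows that, for all dyadic $n\ge2L_0$ and $\eps\le\eps_0$,
\begin{equation}\label{e:Pilower}
\Pi(n;n,n)\,,\ \Pi(n;2n,n)\,,\ \Pi(n;2n,2n)\ \ge\ 1/4\;,
\end{equation}
provided that $\zeta_0$ was chosen small enough.

\subsection{The plus phase is exponentially mixing}

\begin{proof}[Proof of Theorem~\ref{theo:gap}]
Translation invariance is inherited from $\nu_L$, and the value of the magnetisation follows from Proposition~\ref{prop:LRO}.

We work on $\tilde\Lambda$ and normalise $\TT$ to have norm one. Let $P$ be the projection onto the top even and odd eigenvectors $\Omega_e\ge0$ and $\Omega_o$. By Proposition~\ref{prop:double} and \eqref{e:iota}, $\TT^L-P$ has trace norm at most $Ce^{-2\gamma_*L}$. For large $L$, it follows that
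\[
\|\TT^t(1-P)\|\le e^{-\gamma_*t}\;,\qquad\TT^tP=P+o(1)\quad\text{for }t\le2L\;.
\]
It also follows that $\|\TT^t-P\|_{\rm HS}=o(1)$ for $L/2\le t\le2L$.

With $\sigma$ as in Lemma~\ref{lem:start}, we have $1-o(1)=\av{\sigma_0\sigma_L}=(\Omega_e,\sigma\Omega_o)^2+o(1)$. So $\Omega_o=\sigma\Omega_e+o(1)$ after a choice of sign. The vectors $\psi_\pm=(\Omega_e\pm\Omega_o)/\sqrt2$ then satisfy
\[
\big\||\psi_\pm|-\psi_\pm\big\|=o(1)\;,\qquad P\,\mathbf 1_{\sigma=1}\,P=\psi_+\otimes\psi_++o(1)\;.
\]

Let $F,F'$ be continuous cylinder functions bounded by $1$, supported in slabs of a fixed thickness $R$ which are at distance $t$ from each other. Inserting $F$ into its slab defines an operator $\hat F$ whose kernel is dominated by that of $\TT^R$. Thus $\|\hat F\|\le1$ and
\[
|(\psi_+,\hat F\psi_-)|\le(|\psi_+|,\TT^R|\psi_-|)=o(1)\;.
\]
Up to probability $o(1)$, the event $\bar\phi>0$ coincides with the event that $\sigma=1$ on the cross-section at distance $L$. Therefore
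\begin{align*}
\av{FF'\,|\,\bar\phi>0}&=(\psi_+,\hat F\,\TT^t\hat F'\psi_+)+o(1)\\
&=(\psi_+,\hat F\psi_+)(\psi_+,\hat F'\psi_+)+(\psi_+,\hat F\,\TT^t(1-P)\hat F'\psi_+)+o(1)\;.
\end{align*}
Taking one of the two functions equal to $1$ identifies the factors in the first term with the conditional expectations of $F$ and $F'$. The second term is at most $e^{-\gamma_*t}$ in absolute value. Passing to the limit gives \eqref{e:mixing} for cylinder functions, and the general case follows by density.

If $F$ is the reflection of $F'$, the first line is non-negative up to $o(1)$, which proves reflection positivity. For this choice, \eqref{e:mixing} shows that the spectral measure of the vector associated with $F'-\nu^+(F')$ is supported in $[\gamma_*,\infty)$. Such vectors are dense in the orthogonal complement of the vacuum.
\end{proof}

\section{Application to the dynamical model}\label{sec:dyn}

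For the stationary lattice dynamic and a Lipschitz function $\Theta$, reversibility gives
\begin{equation}\label{e:Dirichlet}
\E|\Theta(\Phi_t)-\Theta(\Phi_0)|^2\le2t\,\av{\|\nabla\Theta\|_{L^2}^2}\;.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{theo:dyn}]
Take $\Theta=\bar\phi$ in \eqref{e:Dirichlet}, so that the right hand side is $2t/V$. By Proposition~\ref{prop:LRO}, the signs of $\bar\Phi_0$ and $\bar\Phi_t$ agree with probability $1-o(1)$. Hence $\nu_L(\,\cdot\,|\,\bar\phi>0)$ is invariant at time $t$ up to $o(1)$ in total variation. By \cite[Sec.~2]{DHYZ25}, the $\nu_L$ are tight in the state space of the dynamic on $\R^3$, and periodic solutions converge to the solution on $\R^3$ when their initial conditions converge. The invariance of $\nu^\pm$ follows.

For the second claim, divide the cubic torus of side $L$ into $N^3$ closed blocks of dyadic side $n$, with $N$ even. Call a block \emph{good} if the averages of $\phi$ over the block and over its six faces all have the same sign and modulus at least $M^*/2$. Otherwise call it \emph{bad}. Good blocks that share a face have the same sign.

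By the chessboard estimate \cite{FILS78}, any $j$ given blocks are all bad with probability at most $z^j$, where $z^{N^3}$ is the probability that every block is bad. We apply the inequality $\Tr\mathsf B^{2j}\le(\Tr\mathsf B^2)^j$ for symmetric operators in each direction. It shows that the partition function restricted to this last event is at most the $(N/2)^3$-th power of the corresponding one on the torus of side $2n$. By \eqref{e:Pilower}, $Z(L,L,L)\ge(cZ(2n,2n,2n))^{(N/2)^3}$. Therefore $z\le Cp^{1/8}$, where $p$ is the probability that a block is bad on the torus of side $2n$. By (C5) and Proposition~\ref{prop:LRO}, we can make $z$ as small as we like by choosing $n$ large, uniformly in $L$ and in small $\eps$.

We now regard the blocks as forming a box. Let $\mathcal C$ range over the $*$-connected clusters of bad blocks, and set $\omega(j)=\min(j,j^{3/2}/N)$. Expanding the product over clusters and counting lattice animals,
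\begin{equation}\label{e:Peierls}
\Big\langle\prod_{\mathcal C}e^{\omega(|\mathcal C|)}\Big\rangle\le\exp\Big(N^3\sum_{j\ge1}(Cz)^j\big(e^{\omega(j)}-1\big)\Big)\le e^{C'zN^2}\;.
\end{equation}

Suppose that $\sum_{\mathcal C}\omega(|\mathcal C|)\le c_0N^2$ for a small constant $c_0$, so that $\sum_{\mathcal C}|\mathcal C|^{3/2}\le c_0N^3$. By the isoperimetric inequality, the complement of each $\mathcal C$ has a component missing at most $C|\mathcal C|^{3/2}$ blocks. The intersection of these components contains more than three quarters of all blocks. Any two of its blocks are connected through good blocks, because minimal separating sets in a box are $*$-connected \cite{Tim13}. By \eqref{e:Peierls}, for small $z$, more than three quarters of the blocks are thus good and of one sign, except with probability $e^{-c_0N^2/2}$.

Let $\tau$ be the projection of $\R$ onto $[-1,1]$. Let $f$ be the mean over all blocks of $\tau(2\phi_B/M^*)$, where $\phi_B$ is the block average, and let $\Theta=\tau(2f)$. We have shown that $|f|>1/2$ except with probability $e^{-cL^2}$. So $\Theta$ is centred, has variance at least $1/2$, and satisfies $\av{\|\nabla\Theta\|_{L^2}^2}\le Ce^{-cL^2}$. Letting $\eps\to0$ in \eqref{e:Dirichlet} gives the bound on the spectral gap.
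\end{proof}

\appendix
\section{Estimates at large mass}

The input for this appendix is the small scale bound of \cite[Sec.~4.1]{BD24}. It states that there are $K_0$ and an integrable function $\varpi$ on $[K_0,\infty)$, independent of $\eps$ and of the cubic torus, such that
\begin{equation}\label{e:BD}
\|G_S-(S-\Delta_\eps)^{-1}(0,\cdot)\|_{L^1}\le\varpi(S)\;,\qquad S\ge K_0\;.
\end{equation}
The counterterm there differs from $c_\eps$ by a bounded amount. By (C1), this only shifts the argument of $\varpi$ and adds a term of order $S^{-2}$.

\begin{proof}[Proof of Lemma~\ref{lem:apriori}]
(1) Let $\chi=\int G_S$. By Lemma~\ref{lem:cover}, $\chi$ increases when a period is doubled. Thus $\chi\le1/S+\varpi(S)$ on every torus. Since $\chi$ decreases in $S$, it follows that $\chi\le C/S$ for $S\ge2K_0$.

For $\kappa\le1/\eps$, let $D(S)=\int G_S(x)(\cosh\kappa|x_i|-1)\,dx$. By (C3), the addition formula for $\cosh$ and reflection symmetry, $-\partial_SD\le D(2\chi+D)$. That is,
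\[
-\partial_S\log(S^2D)\le2\varpi+D\;.
\]
At fixed $\eps$ and large $S$, $G_S$ is bounded by the covariance of the Gaussian measure obtained by dropping the quartic term, by the second Griffiths inequality. Hence $\limsup_{S\to\infty}S^2D\le C\kappa^2$, and $S^2D(S)\le C\kappa^2\exp\int_S^\infty D$. A continuity argument gives
\begin{equation}\label{e:weighted}
D(S)\le C\kappa^2S^{-2}\qquad\text{for }\kappa\le c\min(\sqrt S,\eps^{-1})\;.
\end{equation}
Together with $\chi\le C/S$, this proves (1).

(2) By (C5), the Fourier transform of $G_S$ is at most $C\min(1,|k|^{-2})$. So $\|G_S\|_{5/2}\le C$ by the Hausdorff--Young inequality. Let $|x_i|\ge1$. In the convolution $G_S*G_S(x)$, one of the two arguments has $i$-th coordinate at least $|x_i|/2$ in modulus.

For $S\le\eps^{-2}$, interpolation between $L^1$ and $L^{5/2}$ then gives $G_S*G_S(x)\le Ce^{-c\sqrt S|x_i|}$. For $S\ge\eps^{-2}$, we use \eqref{e:weighted} and $\|G_S\|_\infty\le C\eps^{-3}/S$ to get the bound $C\eps^{-5}S^{-3}e^{-c|x_i|/\eps}$. The claim follows because $G_S\le\int_S^\infty G_{S'}*G_{S'}\,dS'$ by (C3).

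(3) Since $\varpi$ is integrable, there are arbitrarily large $K$ for which $K\varpi(K)$ is arbitrarily small. For such $K$, \eqref{e:BD} shows that the integral of $G_K$ over $[K^{-1/2},2K^{-1/2}]^3$ is at least $c/K$. By (C7), $G_K\ge c\sqrt K$ on $\{|x|_\infty\le K^{-1/2}\}$. This proves the claim on $\tilde\Lambda$. It transfers to $\Lambda$ by Lemma~\ref{lem:cover} and (2).

(4) By (C1), we only need to consider homogeneous systems with mass $m$. Let $p=V^{-1}\log Z$, and let the subscript $\circ$ refer to the unit torus. Since $\Tr\TT^{2a}\le(\Tr\TT^a)^2$, one has $p\le p_\circ$ in every field. On the unit torus, $\av{\bar\phi^2}\le C$ at zero field. By (C3), it follows that $p_\circ(m,2)\le p_\circ(m,0)+C$.

Next, at zero field,
\[
p_\circ(m,0)-p(m,0)=\frac12\int_m^\infty\big(E_\circ(S)-E(S)\big)\,dS\;.
\]
Apply Lemma~\ref{lem:cover} and (2) along successive doublings. This bounds the integral over $S\ge K$, and also $|E_\circ(K)-E(K)|$. For $S\le K$, one has $E(S)\ge E(K)$. On the unit torus, Lemma~\ref{lem:Simon} and (C5) give
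\[
E_\circ(S)\le E_\circ(K)+(K-m)\int G_KG_S\le E_\circ(K)+C\;.
\]
Altogether, $p(m,2)-p(m,0)\le C$. Thus $M(m,1)\le C$ by convexity, and $M\le C(1+H)$ by (C2).

It follows that $\av{e^{\pm\bar\phi}}\le C_H$, which bounds the zero mode of $G$. By (C5), the other Fourier coefficients are at most $C|k|^{-2}$. Those with $|k|\le1$ contribute a bounded function, and the remaining ones contribute a function bounded in $L^{5/2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
Let $\mathcal S_0$ be the slab. Obtain $\mathcal S_j$ from $\mathcal S_{j-1}$ by moving both faces inwards by $c_0\ell2^{-j/2}$, with $c_0$ so small that every $\mathcal S_j$ has thickness at least $\ell/2$. Set $K_j=4^{j-1}K$. At stage $j\ge1$, the mass is at least $K_j$ on $\mathcal S_{j-1}$, and we raise it continuously to at least $K_{j+1}$ on $\mathcal S_j$.

During this stage, apply Lemma~\ref{lem:Simon} with $W=(K_j-\mu)_+$. This function vanishes on $\mathcal S_{j-1}$, and $G^W\le G_{K_j}$. Since $\int g(x,\cdot)\le CV$, Lemma~\ref{lem:apriori}(1) gives
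\[
\int_{\mathcal S_j}g(x,y)\,dy\le CVe^{-c\ell2^{j/2}}\;.
\]
By \eqref{e:GHS}, the stage lowers $M(x)$ by at most $CV4^je^{-c\ell2^{j/2}}$. These losses sum to at most $CVe^{-c\ell}$.

We stop at the first $j$ with $K_j\ge\eps^{-2}$, and then weaken the bonds across the central plane continuously to zero. Throughout, the same argument bounds the integral of $g(x,\cdot)$ over the endpoints of these bonds by $CVe^{-c\ell/\eps}$. By \eqref{e:GHS}, the additional loss is at most $C\eps^{-2}Ve^{-c\ell/\eps}$. Restoring the original mass can only increase $M(x)$.
\end{proof}

\end{document}
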